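\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathcal F}
\newcommand{\Ph}{\mathcal P}
\newcommand{\Le}{\mathcal L}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Mm}{\mathsf M}
\newcommand{\e}{\mathrm e}
\newcommand{\im}{\mathrm i}
\newcommand{\norm}[1]{\left\|#1\right\|}
\numberwithin{equation}{section}

\begin{document}

\title{Soliton resolution for classical particles coupled to a
Klein--Gordon field}
\author{Claude}
\date{Autonomous unpublished manuscript}
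\maketitle

\begin{abstract}
We consider an extended relativistic particle coupled to a massive
scalar field in three dimensions. We prove that, as $t\to\pm\infty$,
every finite energy solution splits in the energy norm into a soliton
and a free wave. Neither the data nor the coupling are small. The form
factor has to satisfy the Wiener condition, or a weaker condition which
holds generically. For any number of particles with charges of one sign,
we show that bounded trajectories relax to the equilibria and, under the
Wiener condition, that the field approaches a sum of solitons in time
average. The proof combines a reduction of the translation
symmetry with a rigidity theorem: a charge which emits no massive
radiation moves uniformly.
\end{abstract}

\section{Introduction}

This paper is about the long time behaviour of an extended particle
interacting with a massive scalar field in $\R^3$. We will show that
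every solution of finite energy eventually consists of a soliton and of
free radiation. For a single particle the equations are
\begin{equation}\label{one}
\ddot\psi=\Delta\psi-m^2\psi-\rho(x-q),\quad
\dot q=\frac{p}{\sqrt{1+|p|^2}},\quad
\dot p=\int\psi\,\nabla\rho(x-q)\,dx,
\end{equation}
where $m>0$ and the form factor $\rho$ is a real Schwartz function. The
system is Hamiltonian and translation invariant. For each velocity
$|v|<1$ it has a soliton, in which the particle and its field move
uniformly. The soliton resolution conjecture, in the forms given in
\cite{Sof06,KK20}, predicts that the solitons attract all the solutions.

For $m=0$, attraction in local energy norms was proved by Komech and
Spohn \cite{KS98} under the Wiener condition
\begin{equation}\label{wiener}
\hat\rho(k)\neq0\quad\text{for all }k\in\R^3 .
\end{equation}
See \cite{KSK97} for a particle in a confining potential and
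\cite{IKM04,Spo04} for the Maxwell field. For $m>0$ we know of two
results, both perturbative. Imaikin, Komech and Markowich \cite{IKM03}
treated small $\rho$. Imaikin, Komech and Vainberg \cite{IKV06} treated,
under \eqref{wiener}, data which are close to a soliton in a weighted
norm. As far as we know the general case has remained open; see the
survey \cite{KK20}. Here we settle it, for all the data in the energy
space and for couplings of any size.

The mass changes the nature of the problem. When $m=0$ the field
radiated in a given direction is a convolution of the acceleration,
suitably reparametrized, and Wiener's Tauberian theorem gives
$\ddot q\to0$. When $m>0$ there is no such formula. An oscillation of
frequency $\omega_0\ll m$ radiates only through its harmonics of order at
least $m/\omega_0$. This is the mechanism of the nonlinear Fermi Golden
Rule \cite{Sig93,SW99,BC11}, whose nondegeneracy is usually an
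assumption, even for small oscillations. We have to prove that radiation
occurs for motions which need not be small, periodic or bounded.

\medskip

Our treatment of translations resembles that in Bambusi's work
\cite{Bam13} on the ground states of NLS (see also \cite{Cuc14}). Since
the generator is unbounded, the flows are written there as an element of
the group composed with a smoothing perturbation of the identity, and
derivatives are moved onto the soliton. The momentum of the remainder
does not feel the group factor. It is treated as a separate finite
dimensional variable, which fixes the parameters of the soliton. A similar
structure appears in the whole phase space of \eqref{one}.

The new ingredient is Theorem \ref{rigid}, which takes the place of the
normal form and of the Golden Rule hypothesis of \cite{Bam13}. It says
that a charge which does not radiate moves uniformly. It is a kinematic
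statement, in which the equation of motion of the particle plays no role.

\medskip

The proof goes as follows. Conservation of energy implies that every
limit of time translates of the trajectory is nonradiating. We
differentiate this condition $n$ times along a complex null direction in
momentum space. The outcome is that the $n$-th power of a complex
transversal coordinate of the particle is, up to a Volterra correction,
an entire function whose exponential type does not depend on $n$. Taking
$n$-th roots removes the Volterra correction, and with it the mass. What
is left is an inequality of Schwarz lemma type, which forces uniform
motion. Hence $\ddot q\to0$. From then on the velocity varies slowly, and
the reduced equation for $\ddot q$ can be inverted in $L^2$ by freezing
its coefficients. This gives scattering, and conservation of momentum
gives convergence of the velocity.

\medskip

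Several ideas are borrowed. For $m=0$ the passage to the comoving
frame is already in \cite{KS98}. The integral equation for the
acceleration is the basis of the small coupling theory
\cite{IKM03,Spo04}, and a matrix like the symbol in Lemma \ref{frozen} is
analysed in \cite{IKV06}. Freezing the velocity is in the spirit of the
lemma of Beceanu \cite{Bec12} and Perelman in \cite[Appendix B]{Bam13}.
The closest precedent of Theorem \ref{rigid} is the work of Komech and
Komech \cite{KK07} on a nonlinear oscillator fixed at a point. They show
that limit trajectories have bounded time spectrum, and conclude by the
Titchmarsh theorem. A wandering source has no such bound on its spectrum,
and Proposition \ref{entire} is our substitute. The way we take $n$-th
roots goes back to Hartogs' theorem on separate analyticity.

The method applies to several particles as well. There we obtain
relaxation of all bounded trajectories. For unbounded ones we only obtain
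a result in time average.

\medskip

Section \ref{results} contains the statements and Section \ref{frame} the
reduction. The rigidity theorem is proved in Section \ref{nonrad} and is
applied to the dynamics in Section \ref{relax}. In Section \ref{disp} we
prove scattering. The two appendices deal with the genericity of the
assumptions and with the freezing of the coefficients.

\section{Soliton resolution in the particle--field system}\label{results}

We consider $N$ particles with masses $M_j>0$ and charges $e_j>0$, in a
potential $V\in C^2(\R^{3N})$ which is bounded from below:
\begin{equation}\label{sys}
\begin{gathered}
\ddot\psi=\Delta\psi-m^2\psi-\sum_je_j\rho(x-q_j),\qquad
\dot q_j=\frac{p_j}{(M_j^2+|p_j|^2)^{1/2}},\\
\dot p_j=-\nabla_{q_j}V(q)+e_j\int\psi\,\nabla\rho(x-q_j)\,dx .
\end{gathered}
\end{equation}
System \eqref{one} is the case $N=M_1=e_1=1$, $V=0$. A solution has
\emph{finite energy} if $(\psi,\dot\psi)$ is continuous with values in the
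real space $\F:=H^1(\R^3)\times L^2(\R^3)$. Such solutions are global
(Lemma \ref{apriori}). We write $W(t)$ for the free Klein--Gordon group on
$\F$, and
$$
\hat f(k):=(2\pi)^{-3/2}\int\e^{-\im k\cdot x}f(x)\,dx,\qquad
\omega(k):=\sqrt{|k|^2+m^2}.
$$
The field of the soliton with velocity $|v|<1$ is
$$
S_v:=(\psi_v,-v\cdot\nabla\psi_v),\qquad
\hat\psi_v:=-\frac{\hat\rho}{\omega^2-(v\cdot k)^2}.
$$
The first of the following assumptions is always in force.
\begin{itemize}
\item[(H1)] $m>0$ and $\rho$ is a real Schwartz function.
\item[(H2)] There are two linearly independent unit vectors
$\theta_1,\theta_2$ such that $\hat\rho(\kappa\theta_i)\ne0$ for $i=1,2$
and all real $\kappa$ of large modulus.
\item[(H3)] For $|v|<1$ and $E>m\sqrt{1-|v|^2}$, the function $\hat\rho$
does not vanish identically on the ellipsoid
$\Sigma_{v,E}:=\{k:\omega(k)-v\cdot k=E\}$.
\end{itemize}
The Wiener condition \eqref{wiener} implies (H2) and (H3). The next
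proposition is proved in Appendix \ref{appgen}.

\begin{proposition}\label{generic}
Assumptions (H2) and (H3) hold for a residual set of $\rho$, both in the
real Schwartz space and in its subspace of functions supported in a given
closed ball.
\end{proposition}

Our main result is the following.

\begin{theorem}\label{main}
Assume (H1)--(H3). For every finite energy solution of \eqref{one} there
exist velocities $|v_\pm|<1$ and $\Psi_\pm\in\F$ such that, as
$t\to\pm\infty$, one has $\ddot q(t)\to0$, $\dot q(t)\to v_\pm$ and
\begin{equation}\label{resolution}
\norm{(\psi,\dot\psi)(t)-S_{v_\pm}(\cdot-q(t))-W(t)\Psi_\pm}_{\F}\to0 .
\end{equation}
Moreover $\ddot q\in L^2(\R)$.
\end{theorem}

We turn to several particles. The stationary states of \eqref{sys} have
the field $\sum_je_jS_0(\cdot-q_j)$, where $q$ is a critical point of
$$
U(q):=V(q)-\frac12\int\frac{|\hat\rho|^2}{\omega^2}
\Big|\sum_je_j\e^{-\im k\cdot q_j}\Big|^2dk .
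$$

\begin{theorem}\label{confined}
Assume (H1) and (H2). Consider a finite energy solution of \eqref{sys}
with $\sup_{t\geq0}|q(t)|<\infty$; this is automatic if $V(q)\to\infty$ as
$|q|\to\infty$. Then, as $t\to+\infty$, one has $\dot q_j\to0$ and
$\ddot q_j\to0$, the distance of $q(t)$ from the critical set of $U$ tends
to zero, and
$$
(\psi,\dot\psi)(t)-\sum_je_jS_0(\cdot-q_j(t))\to0\quad\text{in }
H^1_{loc}\times L^2_{loc}.
$$
If the critical points of $U$ are isolated, $q(t)$ converges to one of
them.
\end{theorem}

\begin{remark}
Nothing is assumed on the linearization at the stationary states. It may
have any number of internal modes, of arbitrarily small frequency and with
arbitrary resonances.
\end{remark}

Without confinement we need a stronger form of (H2), which is still
implied by \eqref{wiener}.
\begin{itemize}
\item[(H2$'$)] $\hat\rho(k)\neq0$ for all $k$ of large modulus.
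\end{itemize}

\begin{theorem}\label{mean}
Assume (H1) and (H2$'$). Let the first and second derivatives of $V$ be
bounded, for instance $V=0$. Then every finite energy solution of
\eqref{sys} satisfies
$$
\lim_{T\to\infty}\frac1T\int_0^T\Big(\sum_j|\ddot q_j(t)|+
\Big\|\psi(t)-\sum_je_j\psi_{\dot q_j(t)}(\cdot-q_j(t))\Big\|_{L^6}\Big)dt=0 .
$$
\end{theorem}

\begin{remark}
In Theorem \ref{mean} we do not claim that the velocities converge.
Radial form factors whose Fourier transform has arbitrarily large zeros
are not covered by any of the three theorems.
\end{remark}

\section{General framework and the reduction}\label{frame}

We write $A\lesssim B$ for $A\leq CB$, where $C$ may depend on the model
and on the solution under study.

\subsection{Complex coordinates}

Put $a:=(\omega\hat\psi+\im\,\partial_t\hat\psi)/\sqrt2$ and
$g:=\hat\rho/\sqrt2$. The map $(\psi,\dot\psi)\mapsto a$ is a real linear
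isomorphism of $\F$ onto $L^2(\R^3;\C)$, which turns $W(t)$ into
multiplication by $\e^{-\im\omega t}$. The fields $\psi/\sqrt2$ and
$\dot\psi/\sqrt2$ are, respectively, the real part of the inverse Fourier
transform of $a/\omega$ and the imaginary part of that of $a$. The
equations become
\begin{align}
\dot a&=-\im\omega a-\im g\sum_je_j\e^{-\im k\cdot q_j},\label{eqa}\\
\dot p_j&=-\nabla_{q_j}V+2e_j\Im\int\frac k\omega\,\bar g\,
\e^{\im k\cdot q_j}a\,dk,\label{eqp}
\end{align}
and the energy is
$$
H=\norm a_{L^2}^2+2\Re\sum_je_j\int\frac{\bar g}\omega\,
\e^{\im k\cdot q_j}a\,dk+\sum_j(M_j^2+|p_j|^2)^{1/2}+V(q).
$$
We will often use the dispersive estimate \cite[\S7.2]{Hor97}: there is a
continuous seminorm $\norm\cdot_*$ on the Schwartz space such that
\begin{equation}\label{decay}
\sup_{x\in\R^3}\Big|\int h(k)\e^{\im(\omega t-k\cdot x)}dk\Big|
\leq\norm h_*\langle t\rangle^{-3/2}.
\end{equation}
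By density, for $h\in L^1$ the left side tends to zero as $|t|\to\infty$.

\begin{lemma}\label{apriori}
Every finite energy datum gives a unique global solution. It satisfies
$\sup_t\norm{a(t)}_{L^2}<\infty$ and $|\dot q_j|\leq\bar v$ for some
$\bar v<1$. On any time interval on which $\nabla V(q(t))$ and
$\nabla^2V(q(t))$ are bounded, $\ddot q_j$ and $\dddot q_j$ are bounded too.
\end{lemma}

\begin{proof}
In the unknowns $(\e^{\im\omega t}a,q,p)$ the system is an ordinary
differential equation in $L^2\times\R^{6N}$ with a locally Lipschitz right
side. Differentiation shows that $H$ is conserved. The interaction term is
$O(\norm a_{L^2})$, so $\norm a_{L^2}$, $p$ and $V(q)$ stay bounded. This
gives the first two claims. The integral in \eqref{eqp} is bounded. So is
its time derivative, since the unbounded factor $k\cdot\dot q_j-\omega$
falls on the Schwartz function $k\bar g/\omega$.
\end{proof}

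\subsection{Reduced variables}

Let $\Omega_v:=\omega-v\cdot k\geq(1-|v|)\omega$. In the coordinate $a$,
the soliton $S_v$ and its derivative with respect to $v$ are given by
$$
s_v:=-\frac g{\Omega_v},\qquad
\gamma_v:=-\partial_vs_v=\frac{k\,g}{\Omega_v^2}.
$$
For $|v|\leq\bar v$ these are bounded smooth families of Schwartz
functions. Put $v_j:=\dot q_j$ and define $\chi(t)$ by
\begin{equation}\label{ansatz}
a=\sum_je_j\e^{-\im k\cdot q_j}s_{v_j}+\e^{-\im\omega t}\chi .
\end{equation}
Then $\chi$ is bounded in $L^2$. Since $\Omega_vs_v=-g$, equation
\eqref{eqa} becomes
\begin{equation}\label{eqchi}
\dot\chi=\sum_je_j\e^{\im(\omega t-k\cdot q_j)}\gamma_{v_j}\cdot\dot v_j .
\end{equation}

\begin{remark}
For system \eqref{one} we have $a=\e^{-\im k\cdot q}(s_v+\phi)$, and
$(v,\phi)$ are global coordinates on the quotient of the phase space by
the translations. By \eqref{eqchi},
$$
\phi(t)=\e^{-\im(\omega t-k\cdot q(t))}
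\big(\chi(0)+\text{a Schwartz function}\big).
$$
This is the structure of the almost smoothing perturbations of the
identity of \cite{Bam13}. The momentum does not see the first factor, which
leads to \eqref{constraint} below.
\end{remark}

Define the momentum of the field, the mass matrix and the momentum of the
soliton by
$$
\Ph(a):=\int\frac k\omega|a|^2dk,\quad
\Mm(v):=\partial_v\frac v{\sqrt{1-|v|^2}},\quad
P_s(v):=\frac v{\sqrt{1-|v|^2}}+\Ph(s_v).
$$
The matrix $\Mm(v)$ is symmetric and $\Mm(v)\geq1$.

\begin{lemma}\label{reduced}
For a solution of \eqref{one} there is a constant $P\in\R^3$ such that
\begin{align}
\Mm(v)\dot v&=2\Im\int\frac k\omega\,\bar g\,
\e^{-\im(\omega t-k\cdot q)}\chi\,dk,\label{eqv}\\
P_s(v)&=P-\Ph(\chi)-2\Re\int\frac k\omega\,\bar s_v\,
\e^{-\im(\omega t-k\cdot q)}\chi\,dk.\label{constraint}
\end{align}
Furthermore $|P_s(v)-P_s(v')|\geq|v-v'|$ for $|v|,|v'|<1$.
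\end{lemma}

\begin{proof}
Insert \eqref{ansatz} in \eqref{eqp}. The soliton does not contribute,
since $\bar gs_v$ is real, and we get \eqref{eqv}. By \eqref{eqa} and
\eqref{eqp}, the total momentum $P:=p+\Ph(a)$ is conserved. Expanding it
gives \eqref{constraint}. The last claim follows from
$$
\partial_vP_s=\Mm(v)+2\int\frac{k\otimes k\,|g|^2}{\omega\,\Omega_v^3}\,dk
\geq1
$$
and from the convexity of the unit ball.
\end{proof}

\begin{lemma}\label{remainder}
For a solution of \eqref{sys} and $t\geq0$, put
\begin{align*}
Z=(Z^1,Z^2)&:=(\psi,\dot\psi)-\sum_je_jS_{v_j}(\cdot-q_j),\\
Y(t)&:=\sum_j\int_0^t\langle t-s\rangle^{-3/2}|\ddot q_j(s)|\,ds .
\end{align*}
Then, for every ball $\mathcal B$ and as $t\to+\infty$,
$$
\norm{Z(t)}_{H^1(\mathcal B)\times L^2(\mathcal B)}\leq
C_{\mathcal B}Y(t)+o(1),\qquad
\norm{Z^1(t)}_{L^6}\lesssim Y(t)^{2/3}+o(1).
$$
\end{lemma}

\begin{proof}
By \eqref{eqchi} and \eqref{decay}, the norm of $Z(t)-W(t)Z(0)$ in
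$W^{1,\infty}\times L^\infty$ is $O(Y(t))$. Its norm in $\F$ is bounded, and
for $L^6$ we interpolate between $L^2$ and $L^\infty$. The free wave
$W(t)Z(0)$ tends to zero in the two seminorms of the statement. This
follows from \eqref{decay} for Schwartz data, and by density for all data.
\end{proof}

\section{Nonradiating motions}\label{nonrad}

By a \emph{motion} we mean a finite family of curves
$q_j\in C^2(\R;\R^3)$ with $|\dot q_j|\leq\bar v<1$, carrying charges
$e_j>0$. No equation is imposed on them. Let $\Oc:=\{k:\hat\rho(k)\ne0\}$
and
$$
\Phi_\beta(t,x):=\int\beta(k)\e^{\im(\omega t-k\cdot x)}dk,\qquad
\beta\in C_c^\infty(\Oc).
$$

\begin{definition}\label{defnr}
A motion is \emph{nonradiating} if
\begin{equation}\label{nr}
\sum_je_j\int_\R\Phi_\beta(t,q_j(t))\,dt=0\qquad\text{for all }
\beta\in C_c^\infty(\Oc).
\end{equation}
It is \emph{recurrent} if $q_1(0)=0$, the ratios $q_j(t)/t$ have a common
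limit as $t\to+\infty$ and, for all $\epsilon,S>0$, the set of $\tau>0$ such
that
\begin{equation}\label{return}
|q_j(\tau+t)-q_1(\tau)-q_j(t)|<\epsilon\qquad\text{for all }j
\text{ and }|t|\leq S
\end{equation}
has positive lower density.
\end{definition}

The integrals in \eqref{nr} converge by \eqref{decay}, and the condition is
invariant under translations of space and time.

\begin{theorem}\label{rigid}
Consider a nonradiating motion.
\begin{itemize}
\item[(i)] If (H2) holds and there is only one curve, then $\ddot q\equiv0$.
\item[(ii)] If (H2) holds and all the curves are bounded, then
$\dot q_j\equiv0$ for all $j$.
\item[(iii)] If (H2$'$) holds and the motion is recurrent, then
$\ddot q_j\equiv0$ for all $j$.
\end{itemize}
\end{theorem}

The proof takes the next three subsections. In them a nonradiating motion
is fixed, and constants may depend on it.

\subsection{Moments in light cone coordinates}

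Fix a unit vector $\theta$, orthonormal coordinates with
$x^3=\theta\cdot x$, and a number $\eta\in\C$. Only $\eta=0$ is needed for
(i) and (ii). Define
\begin{gather*}
u:=t-x^3,\qquad z:=x^1+\im x^2+\eta u,\\
w:=t+x^3+2\Re\big(\bar\eta(x^1+\im x^2)\big)+|\eta|^2u ,
\end{gather*}
so that $uw-|z|^2=t^2-|x|^2$. There is a diffeomorphism
$(\lambda,\zeta)\mapsto k(\lambda,\zeta)$ of $(0,\infty)\times\C$ onto $\R^3$
such that
\begin{equation}\label{phase}
\omega(k)t-k\cdot x=\lambda u+\frac{m^2+|\zeta|^2}{4\lambda}\,w
-\Re(\bar\zeta z).
\end{equation}
For $\eta=0$ it is given by $k^1+\im k^2=\zeta$ and
$k^3=\lambda-(m^2+|\zeta|^2)/(4\lambda)$. The general case differs from this
one by an orthochronous Lorentz transformation.

We call $(\theta,\eta)$ \emph{admissible} if $k(\lambda,0)\in\Oc$ for all
large $\lambda$. Under (H2) the four pairs $(\pm\theta_i,0)$ are admissible.
Under (H2$'$) all the pairs are, because $\omega(k(\lambda,0))\geq\lambda$.
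From now on $(\theta,\eta)$ is admissible.

Along the $j$-th curve $du/dt\in[1-\bar v,2]$, so $u$ can be taken as a
parameter. Let $t_j(u),z_j(u),w_j(u)$ be the values of $t,z,w$ on the curve.
They are $C^2$ functions on $\R$, with a common Lipschitz constant $L$. The
weights $c_j:=e_jt_j'$ are continuous, bounded and positive. Put
$\mu:=m^2/4$, and fix $\Lambda\geq m\sqrt L$ such that $k(\lambda,0)\in\Oc$
for $\lambda>\Lambda$.

\begin{lemma}\label{moments}
For every polynomial $f\in\C[z]$ and every
$b\in C_c^\infty(\R\setminus[-\Lambda,\Lambda])$,
\begin{equation}\label{mom}
\sum_j\int_\R c_j(u)f(z_j(u))\Big(\int b(\lambda)
\e^{\im(\lambda u+\mu w_j(u)/\lambda)}d\lambda\Big)du=0 .
\end{equation}
\end{lemma}

\begin{proof}
First let $b$ be supported in $(\Lambda,\infty)$. For $|\zeta|<m$ define
$$
I(\zeta):=\sum_j\int_\R c_j\,\e^{-\im\Re(\bar\zeta z_j)}
\Big(\int b(\lambda)\e^{\im\lambda u+\im(m^2+|\zeta|^2)w_j/(4\lambda)}
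d\lambda\Big)du .
$$
The $\lambda$-derivative of the phase has modulus at least $|u|/2-C$, and
the higher derivatives are $O(\langle u\rangle)$. By integration by parts,
the inner integral and all its $\zeta$-derivatives decay faster than any
power of $u$, uniformly in $\zeta$. Hence $I$ is smooth and can be
differentiated under the integral signs.

Apply \eqref{nr} with
$\beta(k)dk=b(\lambda)\beta_0(\zeta)\,d\lambda\,d\zeta$, where the test
function $\beta_0$ is supported in a small disc around the origin. By
\eqref{phase} and $e_jdt=c_jdu$ we get $\int\beta_0I=0$. Thus $I=0$ near the
origin.

Now compute $\partial_{\bar\zeta}^nI(0)$. A derivative which falls on a
function of $|\zeta|^2$ produces a factor $\zeta$. Further derivatives in
$\bar\zeta$ do not remove it, so such terms vanish at the origin. A
derivative which falls on $\e^{-\im\Re(\bar\zeta z_j)}$ produces
$-\im z_j/2$. This proves \eqref{mom} for $f=z^n$. In the same way
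$\partial_\zeta^nI(0)=0$ gives the identity with $\bar z_j^n$ in place of
$z_j^n$. Its complex conjugate is \eqref{mom} for $f=z^n$ and $b$ supported
in $(-\infty,-\Lambda)$.
\end{proof}

Introduce the Bessel type kernel
$$
J(s,w):=\sum_{l\geq1}\frac{(\mu w)^ls^{l-1}}{l!\,(l-1)!},\qquad
|J(s,w)|\leq\e^{\mu|w|+|s|},
$$
and define, for a polynomial $f$ and $u\in\R$,
\begin{equation}\label{X}
X_f(u):=\sum_j\Big[c_j(u)f(z_j(u))+
\int_0^uJ(u-s,w_j(s))\,c_j(s)f(z_j(s))\,ds\Big].
\end{equation}

\begin{proposition}\label{entire}
There are constants $C$ and $R$ with the following property. Let $f$ be a
polynomial, $A>0$ and $d\geq0$ an integer, and suppose that
$|f(z_j(u))|\leq A(1+|u|^d)$ for all $j$ and all real $u$. Then $X_f$ extends
to an entire function, and
\begin{equation}\label{type}
|X_f(u)|\leq CA\,4^dd!\,\e^{R|u|},\qquad u\in\C .
\end{equation}
\end{proposition}

\begin{proof}
In this proof $C$ does not depend on $f,A,d$. Put
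$\varphi_j(\lambda,u):=\lambda u+\mu w_j(u)/\lambda$. If $|\lambda|>\Lambda$
and $u\Im\lambda\geq0$, then
\begin{equation}\label{imphase}
\Im\varphi_j=\Big(u-\frac{\mu w_j(u)}{|\lambda|^2}\Big)\Im\lambda
\geq\frac12|u|\,|\Im\lambda|-\frac{\mu|w_j(0)|}\Lambda .
\end{equation}
So the formula
$$
B(\lambda):=\sum_j\int_0^{\pm\infty}c_jf(z_j)\,
\e^{\im\varphi_j(\lambda,u)}du,\qquad|\lambda|>\Lambda,\quad\pm\Im\lambda>0,
$$
with oriented integrals, defines a holomorphic function off the real axis.
It satisfies
\begin{equation}\label{Bbound}
|B(\lambda)|\leq CA\Big(\frac2{|\Im\lambda|}+
d!\Big(\frac2{|\Im\lambda|}\Big)^{d+1}\Big).
\end{equation}

\emph{Continuation across the real axis.} Let $b$ be as in Lemma
\ref{moments}. We have \eqref{imphase} and
$|\partial_\lambda\varphi_j|\geq|u|/2-C$. By integration by parts,
$\int b(\lambda)\e^{\im\varphi_j(\lambda\pm\im\epsilon,u)}d\lambda$ decays
faster than any power as $u\to\pm\infty$, uniformly in
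$0\leq\epsilon\leq1$. By dominated convergence,
$$
\lim_{\epsilon\to0^+}\int b(\lambda)
\big(B(\lambda+\im\epsilon)-B(\lambda-\im\epsilon)\big)d\lambda
$$
equals the left side of \eqref{mom}, which is zero. We now use the
distributional form of Painlev\'e's theorem \cite[Theorems 3.1.12 and
4.4.1]{Hor90}: a function which is holomorphic on both sides of a real
interval, grows at most like a power of $1/|\Im\lambda|$, and has equal
distributional boundary values, extends holomorphically across the
interval. Thus $B$ is holomorphic on all of $\{|\lambda|>\Lambda\}$.

\emph{A uniform bound.} Put $R:=\Lambda+2$. We claim that
\begin{equation}\label{Bunif}
|B(\lambda)|\leq CA\,4^dd!\qquad\text{for }|\lambda|\geq R .
\end{equation}
For $|\Im\lambda|\geq1/2$ this follows from \eqref{Bbound}. Otherwise put
$x:=\Re\lambda$. The function $(1-\xi^2)^{d+1}B(x+\xi)$ is holomorphic near
the disc $|\xi|\leq1$. On its boundary $|1-\xi^2|=2|\Im\xi|$, so by
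\eqref{Bbound} the function is bounded there by $CA4^dd!$. The maximum
principle at $\xi=\im\Im\lambda$, where $|1-\xi^2|\geq1$, proves the claim.

\emph{Inversion.} By \eqref{Bunif}, $B$ is holomorphic at infinity, and by
\eqref{Bbound} it vanishes there. Therefore
$$
B(\lambda)=\sum_{l\geq0}B_l\Big(\frac\im\lambda\Big)^{l+1},\qquad
|B_l|\leq CA\,4^dd!\,R^{l+1}.
$$
The entire function $F(u):=\sum_lB_lu^l/l!$ satisfies the bound
\eqref{type}. For $\pm\Im\lambda>0$ one has
$\int_0^{\pm\infty}u^l\e^{\im\lambda u}du=l!\,(\im/\lambda)^{l+1}$. Hence, for
$\pm\Im\lambda$ large,
$$
B(\lambda)=\int_0^{\pm\infty}F(u)\e^{\im\lambda u}du,\qquad
\e^{\im\mu w/\lambda}=1+\int_0^{\pm\infty}J(s,w)\e^{\im\lambda s}ds .
$$
Insert the second formula in the definition of $B$. For $\pm\Im\lambda$
large the double integral converges absolutely, and we get
$B(\lambda)=\int_0^{\pm\infty}X_f(u)\e^{\im\lambda u}du$. By uniqueness of the
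Laplace transform, $X_f=F$ on both half lines.
\end{proof}

\subsection{Growth of the moments}

We will apply Proposition \ref{entire} to the powers $f^n$ of a fixed
polynomial. The first lemma carries an upper bound from a short interval to
the whole plane. Let $G(u):=\log|u+\sqrt{u^2-1}|\geq0$ be the Green function
of $\C\setminus[-1,1]$ with pole at infinity. It is continuous on $\C$, zero
on $[-1,1]$ and harmonic elsewhere, and
$\log|u|\leq G(u)\leq\log(1+2|u|)$.

\begin{lemma}\label{upper}
Let $F_n$, $n\geq1$, be entire functions, and let $\alpha,\delta>0$ and
$l\in\{0,1\}$. Suppose that
$$
|F_n|\leq C_1\alpha^n\ \text{ on }[-\delta,\delta],\qquad
|F_n|\leq(C_2n^l)^n\ \text{ on }\{|u|=n\}.
$$
Then the functions $n^{-1}\log|F_n|$ are locally uniformly bounded from
above, and
$$
\limsup_{n\to\infty}\frac1n\log|F_n(u)|\leq\log\alpha+l\,G(u/\delta),
\qquad u\in\C.
$$
\end{lemma}

\begin{proof}
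We may assume $C_1\geq1$ and $C_2\geq\alpha$. For $n>\delta$ the inequality
$$
\frac1n\log|F_n(u)|\leq\log\alpha+\frac{\log C_1}n+
\frac{\log(C_2n^l/\alpha)}{\log(n/\delta)}\,G(u/\delta)
$$
holds on the boundary of $\{|u|<n\}\setminus[-\delta,\delta]$. By the maximum
principle it holds for all $|u|\leq n$. Now let $n\to\infty$.
\end{proof}

The second lemma recovers the curves from the moments. Put
$r_f(u):=\max_j|f(z_j(u))|$. We call a real $u\neq0$ a \emph{record point}
if $r_f(s)<r_f(u)$ for all $s\neq u$ in the segment joining $0$ to $u$. If
$r_f(u_1)>r_f(0)$, the first point on the way from $0$ to $u_1$ at which
$r_f$ takes the value $r_f(u_1)$ is a record point.

\begin{lemma}\label{lower}
At a record point, $\limsup_{n\to\infty}|X_{f^n}(u)|^{1/n}=r_f(u)$.
\end{lemma}

\begin{proof}
Write \eqref{X} for $f^n$ and divide by $r_f(u)^n$. The integrals tend to
zero by dominated convergence. So
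$$
r_f(u)^{-n}X_{f^n}(u)=\sum_{j:\,|\zeta_j|=1}c_j(u)\zeta_j^n+o(1),\qquad
\zeta_j:=\frac{f(z_j(u))}{r_f(u)} .
$$
The sum is nonempty and bounded in $n$. By Dirichlet's approximation theorem
there is a sequence $n\to\infty$ along which all the $\zeta_j^n$ in it tend
to $1$. Along this sequence the sum has a positive limit, since $c_j>0$.
\end{proof}

\begin{corollary}\label{bounded}
If the functions $z_j$ are all bounded, they are all constant.
\end{corollary}

\begin{proof}
Take $f(z):=\prod_j(z-z_j(0))$. Then $r_f$ is bounded and $r_f(0)=0$. By
Proposition \ref{entire} with $d=0$, $|X_{f^n}|\leq C_2^n$ on $\{|u|=n\}$.
Given $\alpha>0$, choose $\delta\leq1$ such that $r_f\leq\alpha$ on
$[-\delta,\delta]$. By \eqref{X}, $|X_{f^n}|\leq C_1\alpha^n$ on this
interval. Since $\alpha$ is arbitrary, Lemma \ref{upper} with $l=0$ gives
$|X_{f^n}(u)|^{1/n}\to0$ for every $u$.

By Lemma \ref{lower} there is no record point, so $r_f\equiv0$. Each
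continuous function $z_j$ therefore takes its values in a finite set.
\end{proof}

\subsection{Proof of Theorem \ref{rigid}}

\begin{proof}[Proof of (i)]
Let $\eta=0$ and $\theta\in\{\pm\theta_1,\pm\theta_2\}$. Move an arbitrary
point of the curve to the origin of space-time. Then $z(0)=0$ and
$|z(u)|\leq L|u|$. By Proposition \ref{entire} with $d=n$,
\begin{equation}\label{Xn}
|X_{z^n}(u)|\leq C(4L)^nn!\,\e^{R|u|},\qquad u\in\C.
\end{equation}
Let $\alpha>|z'(0)|$, and choose $\delta\leq1$ such that
$|z(u)|\leq\alpha|u|$ on $[-\delta,\delta]$. By \eqref{X},
$|X_{z^n}(u)|\leq C_1\alpha^n|u|^n$ on this interval. Hence
$F_n(u):=u^{-n}X_{z^n}(u)$ is entire, and $|F_n|\leq C_1\alpha^n$ on
$[-\delta,\delta]$. On the circle $|u|=n$ the factor $u^{-n}$ cancels the
factorial in \eqref{Xn}, so $|F_n|\leq C_2^n$ there. Lemma \ref{upper} with
$l=0$ gives
$$
\limsup_{n\to\infty}|X_{z^n}(u)|^{1/n}\leq\alpha|u|\qquad\text{for all }u .
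$$

If $z(u_1)\neq0$, there is a record point $u$ between $0$ and $u_1$ with
$|z(u)|=|z(u_1)|$. Lemma \ref{lower} gives
$|z(u_1)|\leq\alpha|u|\leq\alpha|u_1|$. Letting $\alpha$ decrease to
$|z'(0)|$ we obtain
\begin{equation}\label{schwarz}
|z(u)|\leq|z'(0)|\,|u|\qquad\text{for all }u\in\R .
\end{equation}
On the other hand,
$$
|z(u)|^2=|z'(0)|^2u^2+\Re\big(\overline{z'(0)}z''(0)\big)u^3+o(u^3).
$$
Since $u$ can have either sign, \eqref{schwarz} forces the cubic coefficient
to vanish. This means that the derivative of $|z'|^2$ is zero at the origin.
The origin was an arbitrary point of the curve, so $|z'|$ is constant.

Let $v=\dot q$, and let $v_\perp$ be its component orthogonal to $\theta$.
Then $|z'|=|v_\perp|/(1-\theta\cdot v)$. Using $-\theta$, we see that
$|v_\perp|/(1+\theta\cdot v)$ is constant as well. So for each of
$\theta=\theta_1,\theta_2$ the distance $|v_\perp|$ from $v$ to the line
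$\R\theta$ is constant, and if it is not zero then $\theta\cdot v$ is constant
too.

If one of the two distances is zero, $v(t)$ lies on one line at a fixed
distance from the other. If neither is zero, $\theta_1\cdot v$,
$\theta_2\cdot v$ and $|v|$ are constant. In both cases $v$ takes at most two
values. Being continuous, it is constant.
\end{proof}

\begin{proof}[Proof of (ii)]
By Corollary \ref{bounded} for the pairs $(\theta_i,0)$, each $\dot q_j(t)$
is parallel both to $\theta_1$ and to $\theta_2$. So it is zero.
\end{proof}

For (iii) we need three classical facts.
\begin{itemize}
\item[(F1)] Let $h_n$ be subharmonic on $\C$ and locally uniformly bounded
from above. Then the upper semicontinuous regularization of $\limsup h_n$ is
subharmonic, and it equals $\limsup h_n$ outside a polar set, hence almost
everywhere on $\R$ \cite[\S3.4]{Ran95}.
\item[(F2)] A subharmonic function $h\not\equiv-\infty$ with
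$h(u)\leq\log^+|u|+C$ has the form
$h(u)=c+\int(\log|u-\xi|-\log^+|\xi|)\,d\nu(\xi)$, where $\nu$ is a positive
measure and $\nu(\C)\leq1$ \cite[Chapter 4]{HK76}.
\item[(F3)] The Hilbert transform $\mathcal H$ satisfies Kolmogorov's
inequality $|\{|\mathcal H\varphi|>y\}|\leq C\norm\varphi_{L^1}/y$.
\end{itemize}

\begin{proof}[Proof of (iii)]
Let $v$ be the common limit of $q_j(t)/t$. Fix $\theta$, put
$\eta_0:=-(v^1+\im v^2)/(1-v^3)$, and denote by $y_j$ the functions $z_j$ of
the pair $(\theta,\eta_0)$. They are Lipschitz, and $y_j(u)=o(u)$ as
$u\to+\infty$. We will show that they are bounded.

\emph{Adding a drift.} Let $\sigma\in\C$ with $|\sigma|=1$, and let $\Gamma$
exceed the Lipschitz constants of the $y_j$. We work with
$\eta=\eta_0+\Gamma\sigma$, for which $z_j(u)=\Gamma\sigma u+y_j(u)$. As
$u\to+\infty$ we have $z_j/|z_j|\to\sigma$, so each $|z_j|$ is eventually
strictly increasing. Thus $r(u):=\max_j|z_j(u)|$ satisfies
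$r(u)/u\to\Gamma$, and every large $u$ is a record point for $f=z$.

By Proposition \ref{entire} with $d=n$, Lemma \ref{upper} applies to
$F_n=X_{z^n}$ with $l=\delta=1$. Let $h$ be the regularization of
$\limsup n^{-1}\log|F_n|$. By (F1) and Lemma \ref{lower}, $h$ is subharmonic
and
$$
h(u)\leq\log^+|u|+C,\qquad h(u)=\log r(u)\ \text{ for almost every large }u>0 .
$$
Let $\nu$ be the measure in (F2). Since $h(u)\leq c+\nu(\C)\log(1+|u|)$, it
has mass one.

\emph{The increments of $r$.} Fix $s\in\R$. For almost every real $u$,
$$
h(u+s)-h(u)=\int\log\Big|1+\frac s{u-\xi}\Big|\,d\nu(\xi).
$$
Given $0<\epsilon<1$, split $\nu=\nu'+\nu''$, with $\nu'$ compactly supported
and $\nu''(\C)\leq\epsilon^2$. The contribution of $\nu'$ is
$(s\,\nu'(\C)+o(1))/u$.

For real $u$ we have $\log|u-\xi|=\int_\R\log|u-x|\,P_\xi(dx)$, where $P_\xi$
is the Poisson probability measure of $\xi$, or the Dirac mass if $\xi$ is
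real. Moreover $\log|1+s/u|$ is $\pm\pi$ times the Hilbert transform of the
indicator function of an interval of length $|s|$. So the contribution of
$\nu''$ is $\pi\mathcal H\varphi$, with $\varphi\in L^1\cap L^2$ and
$\norm\varphi_{L^1}\leq|s|\epsilon^2$. By (F3), its modulus exceeds
$\epsilon/T$ only on a set of measure at most $C|s|\epsilon T$. It follows that
$$
\big|u\big(h(u+s)-h(u)\big)-s\big|\leq(2+|s|)\epsilon
$$
for all $u\in[0,T]$ outside a set of measure $C|s|\epsilon T+O(1)$. Now
$\epsilon$ is arbitrary, $r$ is Lipschitz and $r(u)/u\to\Gamma$. Hence, for
every $\epsilon>0$,
\begin{equation}\label{density}
\{u>0:\ |r(u+s)-r(u)-\Gamma s|>\epsilon\}\quad\text{has density zero.}
\end{equation}

\emph{Use of recurrence.} Choose $S$ larger than all the $|t_j(0)|$ and
$|t_j(s)|$. Let $\tau$ satisfy \eqref{return} and put
$u:=\tau-\theta\cdot q_1(\tau)$. Such values of $u$ form a set of positive
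lower density. For the translated motion $q_j(\tau+\cdot)-q_1(\tau)$, the role
of $z_j$ is played by $z_j(u+\cdot)-z_1(u)$. So \eqref{return} gives
$$
z_j(u+s')=z_1(u)+z_j(s')+O(\epsilon),\qquad s'\in\{0,s\}.
$$
Since $z_1(u)$ tends to infinity in the direction $\sigma$, we deduce that, as
$u\to+\infty$ in this set,
$$
r(u+s')=|z_1(u)|+\max_j\Re\big(\bar\sigma z_j(s')\big)+O(\epsilon)+o(1).
$$
Subtract the two cases, compare with \eqref{density}, and let $\epsilon\to0$.
The result is
$$
\max_j\Re\big(\bar\sigma y_j(s)\big)=\max_j\Re\big(\bar\sigma y_j(0)\big)
\qquad\text{for all }s\in\R.
$$

Taking $\sigma=\pm1,\pm\im$ shows that the $y_j$ are bounded. By Corollary
\ref{bounded} they are constant. In other words, for every $\theta$,
$$
\frac{(\dot q_j)_\perp}{1-\theta\cdot\dot q_j}=\frac{v_\perp}{1-\theta\cdot v}.
$$
Choosing $\theta=\theta_0$ with $v\in\R\theta_0$ gives
$\dot q_j\in\R\theta_0$. Choosing then $\theta$ orthogonal to $\theta_0$ gives
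$\dot q_j=v$.
\end{proof}

\section{Relaxation of the accelerations}\label{relax}

We return to the solutions of \eqref{sys}.

\begin{lemma}\label{limit}
Let $t_n\to+\infty$ and $q_j^n(t):=q_j(t_n+t)-q_1(t_n)$. Suppose that, for
each $j$, either $q_j^n$ converges in $C^2_{loc}(\R)$ or
$|q_j^n(0)|\to\infty$. Then the limits of the convergent curves form a
nonradiating motion.
\end{lemma}

\begin{proof}
Let $a_\infty$ be a weak limit in $L^2$ of $\e^{\im\omega T}a(T)$ along some
sequence $T\to+\infty$. By \eqref{eqa},
$$
\e^{\im\omega T}a(T)-a(0)=-\im g\sum_je_j\int_0^T
\e^{\im(\omega t-k\cdot q_j(t))}dt .
$$
Let $\beta\in C_c^\infty(\Oc)$. Multiply by
$\im\beta g^{-1}\e^{-\im(\omega t_n-k\cdot q_1(t_n))}$, integrate in $k$, and
let $T\to+\infty$ along the sequence. We get
$$
\int\frac{\im\beta}g\big(a_\infty-a(0)\big)
\e^{-\im(\omega t_n-k\cdot q_1(t_n))}dk
=\sum_je_j\int_{-t_n}^\infty\Phi_\beta(t,q_j^n(t))\,dt .
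$$
The amplitude on the left is a fixed $L^1$ function, so the left side tends
to zero as $n\to\infty$. On the right we use dominated convergence, with the
majorant given by \eqref{decay}. The escaping curves do not contribute,
because $\Phi_\beta(t,\cdot)$ vanishes at infinity.
\end{proof}

\begin{corollary}\label{acc}
Under (H2), every finite energy solution of \eqref{one} satisfies
$\ddot q(t)\to0$ as $t\to+\infty$.
\end{corollary}

\begin{proof}
By Lemma \ref{apriori} and Ascoli's theorem, every sequence $t_n\to+\infty$
has a subsequence along which $q^n$ converges in $C^2_{loc}$. By Lemma
\ref{limit} and Theorem \ref{rigid}(i), the limit has zero acceleration. So
$\ddot q(t_n)\to0$ along the subsequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{confined}]
The same argument, with Theorem \ref{rigid}(ii), gives $\dot q_j\to0$ and
$\ddot q_j\to0$. Then $Y(t)\to0$ in Lemma \ref{remainder}, and
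$S_{v_j}\to S_0$ in $\F$. This proves the claim on the field.

Since $q$ is bounded and $\psi$ is bounded in $L^2$, we may now replace $\psi$
by $\sum_ie_i\psi_0(\cdot-q_i)$ in the equation for $p_j$, with an error
$o(1)$. This gives $\dot p_j=-\nabla_{q_j}U(q)+o(1)$. As $\dot p_j\to0$, we
obtain $\nabla U(q(t))\to0$. So the set of limit points of $q(t)$, which is
compact and connected, consists of critical points of $U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mean}]
Suppose that the time average of each $|\ddot q_j|$ tends to zero. Then so
does that of $Y$, and Lemma \ref{remainder} with H\"older's inequality gives
the claim on the field. So, up to a relabelling, it is enough to study
$|\ddot q_1|$.

Let $\mathcal Y$ be the set of the curves $c\in C^2(\R;\R^3)$ with
$|\dot c|\leq\bar v$, $|\ddot c|\leq C$ and $\operatorname{Lip}\ddot c\leq C$,
where the constants come from Lemma \ref{apriori}. We give it the topology of
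$C^2_{loc}$. The subsets on which $|c(0)|$ does not exceed a given constant
are compact. We compactify $\mathcal Y$ by adding one point $\infty$. Let
$\mathcal X$ be the set of the $N$-tuples in $(\mathcal Y\cup\{\infty\})^N$
with $c_1\neq\infty$ and $c_1(0)=0$. It is compact and metrizable, and it
carries the continuous flow
$$
c_j\mapsto c_j(\tau+\cdot)-c_1(\tau),\qquad\infty\mapsto\infty .
$$
After a translation, our solution defines a point of $\mathcal X$. By Lemma
\ref{limit}, the finite components of any point of its omega-limit set form a
nonradiating motion.

Suppose that the time average of $|\ddot q_1|$ does not tend to zero. The
Krylov--Bogolyubov construction and ergodic decomposition then give an ergodic
invariant probability measure on the omega-limit set, for which
$\{\ddot c_1(0)\neq0\}$ has positive measure. Apply Birkhoff's theorem to the
functions $\dot c_j(0)$, defined as zero when $c_j=\infty$, and to the
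indicator functions of a countable base of open sets. We find a point of the
support of the measure such that $\ddot c_1(0)\ne0$, the ratio $c_j(t)/t$
converges for each finite component, and the orbit returns to every
neighbourhood of the point with positive frequency.

The last property is the requirement on \eqref{return}. It also shows that
$c_j(\tau)-c_1(\tau)$ is bounded along a sequence $\tau\to+\infty$, so the
limits of $c_j(t)/t$ coincide. Thus the finite components form a recurrent
nonradiating motion with $\ddot c_1(0)\neq0$. This contradicts Theorem
\ref{rigid}(iii).
\end{proof}

\section{Dispersive estimates}\label{disp}

In this section we prove Theorem \ref{main}. We fix a solution of \eqref{one}
and assume (H1)--(H3). By reversibility it is enough to consider
$t\to+\infty$.

\subsection{The equation for the acceleration}

\begin{lemma}\label{smoothing}
Let $h_t$ be a bounded continuous family of Schwartz functions. Then,
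uniformly in the bounded interval $I$,
\begin{align*}
\Big\|\int_I\e^{\im(\omega s-k\cdot q(s))}h_s\,y(s)\,ds\Big\|_{L^2_k}
&\lesssim\norm y_{L^2(I)},\\
\Big\|\int\bar h_t\,\e^{-\im(\omega t-k\cdot q(t))}\chi_0\,dk\Big\|_{L^2_t(I)}
&\lesssim\norm{\chi_0}_{L^2}.
\end{align*}
\end{lemma}

\begin{proof}
By \eqref{decay}, the square of the first left side is at most
$C\iint\langle s-s'\rangle^{-3/2}|y(s)||y(s')|\,ds\,ds'$, and Young's
inequality applies. The second estimate is the dual of the first.
\end{proof}

Fix $T\geq0$. Integrate \eqref{eqchi} from $T$ to $t$ and insert the result in
\eqref{eqv}. We obtain
\begin{equation}\label{volterra}
\Le\dot v=f_T,\qquad
f_T(t):=2\Im\int\frac k\omega\,\bar g\,
\e^{-\im(\omega t-k\cdot q(t))}\chi(T)\,dk,
\end{equation}
where
\begin{align*}
(\Le y)(t)&:=\Mm(v(t))y(t)-\int_T^tK\big(t-s,q(t)-q(s),v(s)\big)y(s)\,ds,\\
K(\tau,x,v)&:=-2\int\frac{k\otimes k\,|g|^2}{\omega\,\Omega_v^2}
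\sin(\omega\tau-k\cdot x)\,dk .
\end{align*}
By Lemma \ref{smoothing}, $f_T\in L^2(T,\infty)$. For $|v|\leq\bar v$ the
kernel $K$ is Lipschitz in $(x,v)$, uniformly in $\tau$, and by \eqref{decay}
\begin{equation}\label{Kdecay}
|K(\tau,x,v)|\lesssim\langle\tau\rangle^{-3/2}.
\end{equation}
The kernel is not small. To invert $\Le$ we first take a constant velocity
$v$, and put
$$
K_v(\tau):=K(\tau,v\tau,v),\qquad
(\Le_vy)(t):=\Mm(v)y(t)-\int_T^tK_v(t-s)y(s)\,ds .
$$

\begin{lemma}\label{frozen}
There is $C$ such that $\norm y_{L^2(T,T')}\leq C\norm{\Le_vy}_{L^2(T,T')}$ for
all $|v|\leq\bar v$, all $T<T'$ and all $y\in L^2(T,T')$.
\end{lemma}

\begin{proof}
For $\Im\zeta\geq0$ consider the symbol
$$
D_v(\zeta):=\Mm(v)-\int_0^\infty K_v(\tau)\e^{\im\zeta\tau}d\tau .
$$
By \eqref{Kdecay} and dominated convergence, $v\mapsto K_v$ is continuous with
values in $L^1$. So $D_v(\zeta)$ is continuous in $(v,\zeta)$, is holomorphic
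for $\Im\zeta>0$, and tends to $\Mm(v)$ as $|\zeta|\to\infty$, uniformly in
$v$. We show that it is invertible everywhere.

Let $0\ne\xi\in\C^3$ and $E_v:=\min\Omega_v=m\sqrt{1-|v|^2}$. For $\Im\zeta>0$
one has
$\int_0^\infty\sin(\Omega\tau)\e^{\im\zeta\tau}d\tau=\Omega/(\Omega^2-\zeta^2)$.
The coarea formula gives
\begin{gather*}
\bar\xi\cdot D_v(\zeta)\xi=\bar\xi\cdot\Mm(v)\xi+
\int_{E_v}^\infty\frac{n(E)}{E^2-\zeta^2}\,dE,\\
n(E):=\frac2E\int_{\Sigma_{v,E}}
\frac{|k\cdot\xi|^2|g|^2}{\omega\,|\nabla\Omega_v|}\,dS .
\end{gather*}
The function $n$ is continuous and integrable on $(E_v,\infty)$. It is
positive by (H3), because the set $\{k\cdot\xi=0\}$ lies in a plane, and so
contains no open piece of an ellipsoid. Three cases cover the closed half
plane.
\begin{itemize}
\item If $\Im\zeta>0$ and $\Re\zeta\neq0$, the imaginary part of
$\bar\xi\cdot D_v\xi$ is nonzero, since $\Im\zeta^2\neq0$.
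\item If $\Im\zeta>0$ and $|\Re\zeta|\leq E_v$, then $\Re(E^2-\zeta^2)>0$, so
the real part is at least $|\xi|^2$. By continuity this persists for real
$\zeta$ with $|\zeta|\leq E_v$.
\item If $\zeta$ is real and $|\zeta|>E_v$, the imaginary part equals
$\pi n(|\zeta|)/(2\zeta)\neq0$.
\end{itemize}
By compactness, $D_v(\zeta)^{-1}$ is bounded uniformly in $v$ and $\zeta$.

We may take $T=0$. By the Paley--Wiener theorem, the multiplier $D_v^{-1}$
defines a uniformly bounded inverse of $\Le_v$ on $L^2(0,\infty)$. This
inverse commutes with the right shifts, so the restriction of $\Le_v^{-1}f$ to
$(0,T')$ depends only on the restriction of $f$ to $(0,T')$. Extending $y$ by
zero and taking $f=\Le_vy$ gives the estimate.
\end{proof}

The same bound holds when the velocity varies slowly, however far it drifts.
The proof is in Appendix \ref{appfreeze}.

\begin{lemma}\label{slow}
Suppose that $\dot v(t)\to0$ as $t\to+\infty$. Then there are $T$ and $C$ such
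that $\norm y_{L^2(T,T')}\leq C\norm{\Le y}_{L^2(T,T')}$ for all $T'>T$ and
all $y\in L^2(T,T')$.
\end{lemma}

\subsection{End of the proof of Theorem \ref{main}}

By Corollary \ref{acc}, $\dot v\to0$. So Lemma \ref{slow} applies, and
\eqref{volterra} gives
$$
\norm{\dot v}_{L^2(T,T')}\leq C\norm{f_T}_{L^2(T,\infty)}\qquad
\text{for all }T'>T .
$$
Thus $\dot v\in L^2(0,\infty)$. By \eqref{eqchi} and Lemma \ref{smoothing},
$\chi(t)$ converges in $L^2$ to some $\chi_+$.

Now consider \eqref{constraint}. The map $\Ph$ is continuous on $L^2$, so
$\Ph(\chi(t))\to\Ph(\chi_+)$. The last term tends to zero: for large $t$ one
can replace $\chi(t)$ by a fixed Schwartz function, with an arbitrarily small
error, and then apply \eqref{decay}. Hence $P_s(v(t))$ converges. By the last
claim of Lemma \ref{reduced}, $v(t)$ converges to some $v_+$ with
$|v_+|\leq\bar v$. Finally, \eqref{ansatz} gives
$$
\norm{a(t)-\e^{-\im k\cdot q(t)}s_{v_+}-\e^{-\im\omega t}\chi_+}_{L^2}
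\leq\norm{s_{v(t)}-s_{v_+}}_{L^2}+\norm{\chi(t)-\chi_+}_{L^2}\to0,
$$
which is \eqref{resolution}. \qed

\appendix

\section{Proof of Proposition \ref{generic}}\label{appgen}

A translation of $\rho$ does not move the zeros of $\hat\rho$, so we may assume
that the ball is centred at the origin. Both spaces in the statement are
Fr\'echet spaces. For a unit vector $\theta$ and $n\geq1$, let
$\mathcal G_{\theta,n}$ be the set of the $\rho$ such that
$\hat\rho(\kappa\theta)\neq0$ for $1/n\leq\kappa\leq n$. This set is open.

To see that it is dense, take an even test function $\rho_0\geq0$, not
identically zero, whose support is contained both in the ball and in
$\{|x|\leq1/n\}$. Then $\hat\rho_0>0$ on $\{|k|\leq n\}$. For
$\alpha,\alpha'\in\R$, the function
$\rho+\alpha\rho_0+\alpha'\theta\cdot\nabla\rho_0$ lies outside
$\mathcal G_{\theta,n}$ only if
$$
\alpha+\im\kappa\alpha'=-\hat\rho(\kappa\theta)/\hat\rho_0(\kappa\theta)
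\qquad\text{for some }\kappa\in[1/n,n].
$$
Such pairs $(\alpha,\alpha')$ lie on the image of a smooth curve, which has
measure zero in $\R^2$. This proves density.

Intersect the sets $\mathcal G_{\theta,n}$ over all $n$ and over a countable
dense set of directions. For $\rho$ in this residual set, $\hat\rho$ has no zero
on a dense family of open rays. Since $\hat\rho(-k)=\overline{\hat\rho(k)}$,
(H2) holds. Given an ellipsoid, one of the rays meets the open region which it
encloses, and then crosses it. So (H3) holds. \qed

\section{Proof of Lemma \ref{slow}}\label{appfreeze}

Choose a real $\vartheta\in C_c^\infty(-1,1)$ with
$\sum_{n\in\mathbb Z}\vartheta(t-n)^2=1$. For $\ell\geq1$ and $n\geq0$ put
$$
\vartheta_n(t):=\vartheta\Big(\frac{t-T}\ell-n\Big),\qquad
v_n:=v(T+n\ell),\qquad\epsilon:=\sup_{t\geq T}|\dot v(t)| .
$$
Then $\sum_{n\geq0}\vartheta_n^2=1$ on $[T,\infty)$. The norms of $y$ and of
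its transforms are those of $L^2(T,T')$, and the constants do not depend on
$\ell,T,T'$. By Lemma \ref{frozen},
\begin{equation}\label{ims}
\norm y^2=\sum_n\norm{\vartheta_ny}^2\lesssim
\sum_n\norm{\Le_{v_n}(\vartheta_ny)}^2
\lesssim\norm{\Le y}^2+\sum_n\norm{\mathcal R_n}^2,
\end{equation}
where $\mathcal R_n:=\Le_{v_n}(\vartheta_ny)-\vartheta_n\Le y$. Writing
$\mathcal K(t,s):=K(t-s,q(t)-q(s),v(s))$, we have
\begin{align*}
\mathcal R_n(t)={}&\vartheta_n(t)\big(\Mm(v_n)-\Mm(v(t))\big)y(t)\\
&+\int_T^t\vartheta_n(t)\big(\mathcal K(t,s)-K_{v_n}(t-s)\big)y(s)\,ds\\
&+\int_T^t\big(\vartheta_n(t)-\vartheta_n(s)\big)K_{v_n}(t-s)y(s)\,ds .
\end{align*}

Let $T\leq s\leq t$ and $\tau:=t-s$. If $\vartheta_n(t)\neq0$, then
$|v-v_n|\leq\epsilon(\ell+\tau)$ on $[s,t]$, and so
$|q(t)-q(s)-v_n\tau|\leq\epsilon(\ell+\tau)\tau$. By \eqref{Kdecay} and the
Lipschitz property of $K$,
$$
|\mathcal K(t,s)-K_{v_n}(\tau)|\lesssim
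\kappa_1(\tau):=\min\big\{\langle\tau\rangle^{-3/2},\
\epsilon(\ell+\tau)(1+\tau)\big\}.
$$
At most four of the differences $\vartheta_n(t)-\vartheta_n(s)$ are nonzero.
Therefore
$$
\Big(\sum_n|\vartheta_n(t)-\vartheta_n(s)|^2|K_{v_n}(\tau)|^2\Big)^{1/2}
\lesssim\kappa_2(\tau):=\langle\tau\rangle^{-3/2}\min\{1,\tau/\ell\}.
$$
The inequalities of Minkowski and Young now give
$$
\Big(\sum_n\norm{\mathcal R_n}^2\Big)^{1/2}\lesssim
\big(\epsilon\ell+\norm{\kappa_1}_{L^1(0,\infty)}+
\norm{\kappa_2}_{L^1(0,\infty)}\big)\norm y .
$$
We have $\norm{\kappa_2}_{L^1}\lesssim\ell^{-1/2}$. For fixed $\ell$, dominated
convergence gives $\norm{\kappa_1}_{L^1}\to0$ as $\epsilon\to0$. Choose first
$\ell$ large, and then $T$ large, so that $\epsilon$ is small. The last term of
\eqref{ims} can then be absorbed in the left side. \qed

\end{document}
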